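\documentclass[oneside,english]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand\Q{\mathbb{Q}}
\newcommand\Fq{\mathbb{F}_q}
\newcommand\PP{\mathbb{P}}
\newcommand\A{\mathbb{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\Vert#1\right\Vert}
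\newcommand\av[1]{\langle#1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Algebraicity of the Hecke spectrum for curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schwartz space of half-densities on the stack of projectivized vector bundles on a $p$-adic curve of genus at least two has a basis of Hecke eigenvectors, that it embeds in $L^2$ as the span of the eigenfunctions, and that every system of eigenvalues lies in a number field. For curves with good reduction, cusp forms over the residue field lift isometrically. We adapt the induction on dimension of Shem-Tov and Silberman to show that eigenfunctions of growing level cannot concentrate on a proper subvariety.
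\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
We prove that the Hecke spectrum in the analytic Langlands program over a $p$-adic field is algebraic, as predicted by Kontsevich and by Braverman--Kazhdan, for vector bundles of any rank on any curve of genus at least two.

Fix a finite extension $F$ of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\Fq$. Let $X/F$ be a smooth projective geometrically connected curve of genus $g\geq2$. For $n\geq2$ let $\cB$ be the stack of $\PGL_n$-bundles on $X$, with canonical bundle $\omega$. Let $\cB^\circ\subset\cB$ be the variety of stable bundles without automorphisms. Throughout, we consider only those $F$-points of $\cB$ which are projectivizations of vector bundles.

Write $\cS$ for the Schwartz space of half-densities on the stack $\cB$, and $L^2$ for the Hilbert space of half-densities on $\cB^\circ(F)$. For each closed point $x\in X$ and $0<r<n$, the Hecke operator $H_{r,x}$ integrates over the modifications of a bundle of type $r$ at $x$. Definitions are recalled in Section~\ref{sec:notation}.

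\begin{thm}\label{thm:main}
With the notation above:
\begin{enumerate}
\item The space $\cS$ is the direct sum of finite-dimensional joint eigenspaces of the $H_{r,x}$.
\item Integration along fibres defines an injection $\iota\colon\cS\to L^2$ with dense image. The Hecke operators extend continuously to $L^2$, and $\iota(\cS)$ is exactly the linear span of their joint eigenfunctions.
\item For each joint eigenfunction there is a number field containing its eigenvalues for all $r$ and $x$. Every conjugate of this system of eigenvalues over $\Q(\sqrt q)$ also occurs.
\end{enumerate}
\end{thm}

Part of this spectrum comes from the residue field. Suppose $X$ has a smooth projective model over $\cO$ with special fibre $C$. To a finitely supported function $f$ on the $\PGL_n$-bundles on $C$, Braverman and Kazhdan attach a Schwartz half-density. Its value at $E\in\cB^\circ(F)$ is
\begin{equation}\label{eq:Theta}
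\Theta(f)(E)=\sum_{\cE}f(\cE|_C)\abs{\sigma_\cE}^{1/2}.
\end{equation}
Here $\cE$ runs over the extensions of $E$ to the model, and $\sigma_\cE$ generates the $\cO$-line $\omega_\cE$. Up to normalization, $\Theta$ intertwines the classical Hecke operators on $C$ with the $H_{r,x}$ at points whose closure is \'etale over $\cO$.

\begin{thm}\label{thm:cusp}
If $f$ is cuspidal then
$$\norm{\Theta(f)}_{L^2}^2=q^{-\dim\cB}\sum_e\frac{\abs{f(e)}^2}{\#\Aut(e)}\,.$$
In particular, every cuspidal eigenform on $C$ has a nonzero lift.
\end{thm}

By Lafforgue's theorem \cite{Lafforgue}, every irreducible $\ell$-adic local system on $C$ of rank $n$ and trivial determinant therefore contributes to the spectrum.

Theorem~\ref{thm:main} rests on a non-concentration statement. Fix $H=H_{r,x}$ and a regular model of $X$ as in Section~\ref{sec:levels}, so that $\cB$ is defined over $\cO$. A distribution $\psi$ on $\cB$ can be averaged over residue classes modulo $\varpi^N$. This gives a function $\psi_N$ on $\cB(\cO)$. We normalize such functions by their mass $\norm{\cdot}$ on a fixed bounded set of bundles, defined in \eqref{eq:norm}.

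\begin{thm}\label{thm:nonconc}
Let $\psi^{(j)}$ be eigendistributions of $H$ with eigenvalues bounded away from zero. Let $N_j\to\infty$, and suppose that $f_j=|\psi^{(j)}_{N_j}|$ satisfies $\norm{f_j}=1$. Let $Y\to\cB$ be a smooth chart over $\cO$, and let $\nu$ be a weak-* limit of the measures $f_j\,dy$ on $Y(\cO)$. Then for every nowhere dense closed substack $W\subset\cB_F$,
$$\nu\{y\in Y(\cO)\mid y_F\in W\}=0\,.$$
\end{thm}

\subsection{Context: the analytic Langlands program}
Hecke operators for curves over non-archimedean fields were introduced by Braverman--Kazhdan \cite{BK06} and Kontsevich \cite{Kontsevich}. Etingof, Frenkel and Kazhdan \cite{EFK} treated all local fields and conjectured that the spectrum on $L^2$ is discrete. Over $\mathbb{C}$ they proposed a description of it by opers. Over a $p$-adic field no such description is known. One expects instead that the eigenfunctions are Schwartz, that they span the image of the Schwartz space, and hence that the eigenvalues are algebraic \cite{Kontsevich}, \cite[\S5]{BK}. Discreteness alone gives no information on these questions. The non-vanishing in Theorem~\ref{thm:cusp} is raised as an open problem in \cite[\S1.2]{BK}.

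The closest earlier work concerns rank two. For $\PP^1$ with parabolic points discreteness is proved in \cite{EFKP1}, and algebraicity in the case of four points goes back to \cite{Kontsevich}. Kazhdan and Polishchuk \cite{KP} showed that Schwartz half-densities are square-integrable for $\PP^1$ with parabolic points. In higher genus, Braverman, Kazhdan and Polishchuk \cite{BKP} proved, again in rank two, that $\iota$ converges on very stable bundles and that $\cS$ comes from a substack of finite type.

We do not assume any of the conjectures in this area. We do not treat other groups, parabolic structures, non-trivial Brauer classes or positive characteristic, and we do not parametrize the whole spectrum.

\subsection{Discussion}
The averages modulo $\varpi^N$ span a subspace $\cS_N\subset\cS$ stable under $H$. For good reduction this filtration appears in \cite{BK,BKPW}. The spanning set is infinite, since a Hecke modification can make a bundle more unstable. Our proof has four steps.

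\begin{enumerate}
\item Two integral models of the same bundle give a relation in $\cS$. Langton's elementary modification \cite{Langton} of a very unstable model does not raise the level, and we deduce that $\cS_N$ is finite-dimensional. This refines the removal of very unstable strata in \cite{DG,BKP}.
\item Theorem~\ref{thm:nonconc} implies that the eigenvalues of $H$ on $\cS/\cS_N$ tend to zero as $N\to\infty$. It also implies that eigendistributions with nonzero eigenvalue are locally integrable, an analogue of Harish-Chandra's regularity theorem.
\item As the points $x$ collide, products of Hecke operators become orbital integrals. Density of regular orbital integrals then excludes the zero system of eigenvalues.
\item Locally integrable distributions therefore separate the elements of $\cS$. Thus $\iota$ is injective, and the inner product of $L^2$ makes the action semisimple.
\end{enumerate}

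Step (1) already makes each eigenvalue on $\cS$ algebraic. It leaves open the possibility of infinite multiplicities, of Jordan blocks, and of eigendistributions carried by special bundles and hence invisible in $L^2$. Excluding these is the purpose of Theorem~\ref{thm:nonconc}.

\subsection{Sketch of the proof of Theorem~\ref{thm:nonconc}}
The method comes from the work of Shem-Tov and Silberman \cite{STS} on quantum unique ergodicity. To bound the mass of a Hecke eigenfunction near a subvariety, they divide its Hecke translates into transverse and parallel ones, induct on dimension, and control the parallel translates through the stabilizer of the subvariety.

For us the eigenvalue equation gives $\nu\leq CH\nu$. Each bundle $E'$ thus spreads its mass over its Hecke fibre, an irreducible variety. If the fibre is not contained in $W$ it is \emph{transverse}: it meets $W$ in a null set and contributes nothing. Otherwise it is \emph{parallel}. The bundles with parallel fibre form a closed substack $\Par(W)$. If $\Par(W)$ were as large as $W$, a component of $W$ would be stable under a group's worth of modifications, which connect any two bundles in a component of $\cB$. So the dimension drops and we may induct.

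Since the fibres are continuous we need no amplifier, and it is the parallel part which is passed to the inductive hypothesis. A new difficulty is that dimensions of substacks of $\cB$ are not bounded below. The base of the induction is supplied by step (1): on a substack of very negative dimension Langton's procedure never terminates, and such points carry no mass.

\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:finite} carries out step (1). Section~\ref{sec:regular} deduces Theorems~\ref{thm:main} and~\ref{thm:cusp} from non-concentration. Section~\ref{sec:parallel} studies parallel fibres, and Section~\ref{sec:nonconc} proves Theorem~\ref{thm:nonconc}. The last two sections do not use Section~\ref{sec:regular}.

\section{Notation and background}\label{sec:notation}

\subsection{Charts and distributions}
The stack $\cB$ is smooth and has $n$ geometric components. The variety $\cB^\circ$ is dense in it, and $\omega_E=\det R\Gamma(X,\ad E)$. The map to $\cB$ from the stack $\Bun_n$ of vector bundles is smooth.

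A \emph{chart} is a smooth morphism $u\colon Y\to\cB$ from an $F$-variety. We write $Y(F)$ for the open set of points whose bundle lifts to a vector bundle. Near such a point the universal bundle lifts as well, after passing to an \'etale neighbourhood.

A \emph{test density} on $Y$ is a locally constant, compactly supported section of $\abs{\omega_Y}\otimes u^*\abs{\omega}^{-1/2}$ on $Y(F)$. The space $\cS$ is generated by test densities on all charts, subject to $\phi=s_!\phi$ for smooth maps $s$ of charts. Here $s_!$ is integration along fibres, with $\vol(\cO)=1$. On an open substack $[Y/\GL_M]$ this is the space of coinvariants used in \cite[\S2]{BK}. Test densities with values in $\Q(\sqrt q)$, in algebraic trivializations, give $\cS$ a $\Q(\sqrt q)$-structure. We write $\cS^\circ$ for the test densities on the chart $\cB^\circ$.

A \emph{distribution} $\psi$ is a linear functional on $\cS$. Equivalently, it is a family of generalized sections $u^*\psi$ of $u^*\abs{\omega}^{1/2}$, compatible with smooth pullback. It is \emph{locally integrable} if every $u^*\psi$ is. In that case it is the pullback of a measurable half-density on $\cB^\circ(F)$, because the complement of $u^{-1}\cB^\circ$ is null. Passing to fibre products shows that vanishing, or integrability, near a point of a chart depends only on the corresponding bundle.

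\subsection{Elementary modifications}\label{sec:elem}
Let $V$ be a vector bundle on a scheme, $D$ an effective Cartier divisor, and $L\subset V|_D$ a subbundle with quotient $Q$. Then $V'=\ker(V\to Q)$ is a vector bundle, and there is an exact sequence
\begin{equation}\label{eq:flip}
0\to Q(-D)\to V'|_D\to L\to0\,.
\end{equation}
Let $\fa,\fa'$ be the adjoint bundles of $\PP(V),\PP(V')$, and let $\fb=\fa\cap\fa'$. Then
\begin{equation}\label{eq:ab}
\fa/\fb=L^*\otimes Q,\qquad \fa'/\fb=Q(-D)^*\otimes L\,.
\end{equation}
A derivation preserving the ideal of $D$ lifts locally to $V$ so as to preserve $V'$: let it kill a basis adapted to $L$. The differences of such lifts define a class in $H^1(\fb)$. Its images in $H^1(\fa)$ and $H^1(\fa')$ are the Kodaira--Spencer classes of $\PP(V)$ and $\PP(V')$.

\subsection{Hecke operators}
Take $D$ to be a closed point $x\in X$ and $\rk Q=r$. The pairs $(\PP(V),\PP(V'))$, with their identification off $x$, form a stack $\cZ$. Its two projections $p_0,p_1\colon\cZ\to\cB$ are smooth and proper, and their geometric fibres are products of Grassmannians.

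The tangent space along $p_0$ is $\fa/\fb$. Fix a nonzero cotangent vector at $x$. The residue pairing then identifies $\fa'/\fb$ with the dual space, and so
\begin{equation}\label{eq:BD}
p_1^*\omega\simeq p_0^*\omega\otimes\omega_{p_0}^{2}\,.
\end{equation}
This is the Beilinson--Drinfeld isomorphism \cite[Thm.~1.1]{EFK}. It defines $H_{r,x}\psi=p_{0!}p_1^*\psi$.

Concretely, for a chart $Y$ let $Y'=Y\times_{\cB,p_0}\cZ$. It has a projection $\pi\colon Y'\to Y$, and $p_1$ makes it a chart $u'\colon Y'\to\cB$. Then $u^*(H_{r,x}\psi)=\pi_!u'^*\psi$. This formula applies to distributions and preserves local integrability. We use the same notation for the $l$-fold composite $\cZ^l$ of the correspondence.

For nonnegative half-densities on $\cB^\circ(F)$, Fubini's theorem gives
\begin{equation}\label{eq:adjoint}
\int(H_{r,x}\psi)\psi'=\int\psi\,(H_{n-r,x}\psi')\,.
\end{equation}
Accordingly $H_{r,x}$ acts on $\cS$ as the transpose $H_{n-r,x}^t$. It preserves the $\Q(\sqrt q)$-structure. Operators at distinct points commute, again by Fubini. On locally integrable half-densities operators at the same point also commute: the two products integrate the same density over birational varieties (see \cite{BK06} and \cite[Prop.~1.4]{EFK}).

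\subsection{Integral models and levels}\label{sec:levels}
Fix $H=H_{r,x}$. By resolution of singularities for surfaces \cite{Lipman}, choose a regular projective flat model $\cX/\cO$ in which the closure $\bar x$ of $x$ is regular, and whose special fibre $\sum m_iC_i$ has smooth components with normal crossings. Then $\cB$ extends to the smooth $\cO$-stack of $\PGL_n$-bundles on $\cX$.

Put $\cO_N=\cO/\varpi^N$, and write $\cB(\cO)$ and $\cB(\cO_N)$ for the sets of isomorphism classes. Every vector bundle on $X$ extends to $\cX$, as a reflexive sheaf. Conversely every $\cO$-point of $\cB$ lifts to a vector bundle, since $\mathrm{Br}(\cX)=0$ \cite[\S\S2--3]{Brauer}.

An \emph{integral chart} is a smooth map $u\colon Y\to\cB$ from an $\cO$-scheme of finite type. The compact set $Y(\cO)$ has a canonical measure $dy$. Over it we trivialize $\abs\omega^{1/2}$ by $\abs\sigma^{1/2}$, with $\sigma$ an integral generator of $\omega$. A function on $\cB(\cO)$ is called measurable if its pullbacks to integral charts are Borel.

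The fibres of $Y(\cO)\to Y(\cO_N)$ are the \emph{balls of level $N$}. A smooth $\cO$-morphism maps such a ball onto another one, preserving normalized measure. Hence the average of a function $f$, or of a distribution $\psi$, over a ball depends only on the class $e\in\cB(\cO_N)$ of the ball. Denote these averages by $\av f_N(e)$ and $\psi_N(e)$.

Let $\cS_N\subset\cS$ be the span of the functionals $\psi\mapsto\psi_N(e)$. These spaces increase with $N$. Their union is $\cS$, because a distribution with all $\psi_N=0$ vanishes near every bundle.

Replacing $x$ by $\bar x$ extends $\cZ$, with its smooth projections, to $\cO$. It also extends \eqref{eq:BD}, provided the cotangent vector generates $\omega_{\cX/\cO}|_{\bar x}$. We may assume this, since another choice only rescales $H$. As $\bar x$ is the spectrum of a discrete valuation ring, all $F$-points of $Y'$ over $Y(\cO)$ are integral. So $H$ acts on functions on $\cB(\cO)$ by integration along $\pi\colon Y'(\cO)\to Y(\cO)$. Smoothness of $\pi$ and $u'$ gives
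\begin{equation}\label{eq:level}
(H\psi)_N=H(\psi_N),\qquad H^t\cS_N\subset\cS_N\,.
\end{equation}

\section{Finiteness}\label{sec:finite}
In this section we show that $\cS_N$ is finite-dimensional and construct the limit measures. We first need a supply of positive distributions.

\subsection{Local integrability}

\begin{prop}\label{prop:integrable}
Every $h\in\cS^\circ$, regarded as a half-density on $\cB^\circ(F)$, is locally integrable on every chart.
\end{prop}

\begin{proof}
Let $u\colon Y\to\cB$ be a chart and $Y^\circ=u^{-1}\cB^\circ$. Resolve the closure of the graph of $Y^\circ\to\cB^\circ$. This gives a smooth variety $\tilde Y\supset Y^\circ$, proper over $Y\times\cB^\circ$, whose boundary has strict normal crossings. Let $\sigma$ and $\sigma^\circ$ be local generators of the pullbacks of $\omega$ through $Y$ and through $\cB^\circ$. Let $dy$ be a local volume form on $Y$.

By properness it suffices to show that $\abs{\sigma^\circ/\sigma}^{1/2}\abs{dy}$ is locally integrable on $\tilde Y$. Fix a boundary component $D$. Let $j$ be the order of the pole of $\sigma^\circ/\sigma$ along $D$, and let $A-1$ be the order of vanishing of $dy$. We must prove that $A>j/2$.

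Let $R$ be the strict henselization of the local ring of $D$, with uniformizer $t$ and residue field $\kappa$. Our two projective bundles lift to vector bundles on the regular surface $X_R$. After twisting by a line bundle, they have the same generic fibre and satisfy $t^mV_0\subset V_m\subset V_0$ for some $m\geq1$. Here $V_0$ comes from $\cB^\circ$ and $V_m$ from $Y$.

The sheaves $V_i=V_0\cap t^{i-m}V_m$ are reflexive, hence locally free, and $tV_i\subset V_{i+1}\subset V_i$. The quotient $V_i/V_{i+1}$ has projective dimension at most one, so it is a vector bundle on $X_\kappa$. Each step is therefore an elementary modification.

Write $\fa_i$ for the adjoint bundles, $\fb_i=\fa_i\cap\fa_{i+1}$, and $M_i=\fa_{i+1}/\fb_i$. By \eqref{eq:ab} we have $\fa_i/\fb_i\simeq M_i^*$. Comparing determinants of cohomology and using Riemann--Roch gives
\begin{equation}\label{eq:j}
j=\sum_i\bigl(\chi(M_i^*)-\chi(M_i)\bigr)=-2\sum_i\chi(M_i)-2(g-1)\sum_i\rk M_i\,.
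\end{equation}

Let $\cT$ be the cokernel of
$$\bigoplus_{i=0}^{m-1}\fb_i\to\bigoplus_{i=1}^m\fa_i,\qquad(b_i)\mapsto(b_{i-1}-b_i)_{1\leq i\leq m},\quad b_m=0\,.$$
It has a filtration with quotients $M_i$. We claim that the map $\fa_m\to\cT$ from the last summand is onto at the generic point of $X_\kappa$.

At that point choose a basis $(e_a)$ of $V_0$ such that $(t^{\lambda_a}e_a)$ is a basis of $V_m$. Then $V_i$ has exponents $\max(0,\lambda_a+i-m)$. The complex splits according to matrix entries, and in each entry the lattices $\fa_i$ are monotone in $i$. A decreasing entry contributes nothing to $\cT$. An increasing entry contributes the corresponding quotient $\fa_m/\fa_0$. This proves the claim. The cokernel of $\fa_m\to\cT$ thus has finite support, and so $H^1(\fa_m)\to H^1(\cT)$ is onto.

Now consider the maps
$$T_{\tilde Y}(-\log D)\otimes R\longrightarrow T_Y\otimes R\longrightarrow H^1(\fa_m)\longrightarrow H^1(\cT)\,.$$
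The first has cokernel of length $A$. The second is the Kodaira--Spencer map, which is onto because $u$ is smooth.

By Section~\ref{sec:elem}, a logarithmic vector field has classes in every $H^1(\fb_i)$. Consecutive ones have the same image in $H^1(\fa_i)$, so together they map to $(0,\dots,0,k)$, where $k\in H^1(\fa_m)$ is the Kodaira--Spencer class. Hence the composite of the three maps is zero, and
$$A\geq\operatorname{length}H^1(\cT)\geq-\sum_i\chi(M_i)=\frac j2+(g-1)\sum_i\rk M_i\,.$$
This suffices unless every $M_i$ vanishes. In that case $j=0$, while $A\geq1$.
\end{proof}

It follows that for a test density $\phi$ the fibre integral $u_!\phi$ converges absolutely almost everywhere on $\cB^\circ(F)$. This defines the map $\iota$. By Fubini,
\begin{equation}\label{eq:iota}
\av{\phi,\psi}=\int\iota(\phi)\,\psi\qquad\text{for locally integrable }\psi.
\end{equation}

\subsection{Reduction theory}
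We measure degrees and Euler characteristics on the $C_i$ over $\Fq$. Let $V$ be a vector bundle of rank $n$ on $C_i$, with Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_n$ and mean slope $\mu$. Its normalized polygon is $P_s(V)=\mu_1+\dots+\mu_s-s\mu$. For a point $\PP(V)$ of $\cB(\cO)$ or $\cB(\cO_N)$, set
$$I=\sum_im_i\sum_{s=1}^{n-1}P_s(V|_{C_i})\,.$$

For each $d$, the subset $\{I\leq d\}$ of $\cB(\cO_N)$ is finite. Indeed, the restrictions to the $C_i$ lie in bounded families over a finite field. There are then finitely many ways to glue them, and finitely many ways to lift through each nilpotent thickening.

\begin{defn}
A point is \emph{deep} if on some component $C_i$ there is a gap
$$\mu_a-\mu_{a+1}>\abs{\deg\omega_{C_i}}+\abs{C_i^2}.$$
Otherwise it is \emph{shallow}. For each deep class in $\cB(\Fq)$ fix one such pair $(i,a)$. For deep $\cE\in\cB(\cO)$, let $\cL\cE$ be its elementary modification along $C_i$, with $L$ the Harder--Narasimhan subbundle of rank $a$.
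\end{defn}

At each level there are finitely many shallow points. For a function $f\geq0$ we put
\begin{equation}\label{eq:norm}
\norm f=\sum_{e\in\cB(\Fq)\text{ shallow}}\av f_1(e)\,.
\end{equation}

The bundles $\cE$ and $\cL\cE$ have the same generic fibre. By \eqref{eq:ab}, the gap condition and Serre duality,
\begin{equation}\label{eq:vanish}
H^0(\fa/\fb)=0,\qquad H^1(\fa'/\fb)=0\,.
\end{equation}
Moreover
\begin{equation}\label{eq:weight}
c(\cE):=\abs{\sigma_{\cL\cE}/\sigma_\cE}^{1/2}=q^{(\chi(\fa'/\fb)-\chi(\fa/\fb))/2}\geq q^{1/2},
\end{equation}
and $c(\cE)$ depends only on $\cE$ modulo $\varpi$.

\begin{lem}\label{lem:monotone}
$I(\cL\cE)\leq I(\cE)$.
\end{lem}

\begin{proof}
Put $\tau_s=\min(s,a)-sa/n$ and $b=-C_i^2\geq0$. By \eqref{eq:flip}, the polygon of $V'|_{C_i}$ lies below that of $L\oplus Q(-C_i)$. Since the gap exceeds $b$, the latter polygon is $P_s(V|_{C_i})-b\tau_s$.

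For $j\neq i$ let $\delta=C_i\cdot C_j$. A subbundle of rank $s$ of $V|_{C_j}$ loses at least $\delta\max(0,s-a)$ in degree when intersected with $V'|_{C_j}$. The mean slope drops by $\delta(n-a)/n$. Since $P_s+\delta\tau_s$ is concave in $s$, we get
$$P_s(V'|_{C_j})\leq P_s(V|_{C_j})+\delta\tau_s\,.$$
Now sum over the components, using $\sum_{j\neq i}m_j\,C_i\cdot C_j=m_ib$.
\end{proof}

The next lemma says that $\cL$ does not raise the level.

\begin{lem}\label{lem:Langton}
For each deep $e\in\cB(\cO_N)$ there is a probability vector $\Pi_N(e,\cdot)$ on $\{I\leq I(e)\}\subset\cB(\cO_N)$ with the following property. Put $\Phi_N(e,e')=c(e)\Pi_N(e,e')$. Then for all measurable $f\geq0$ and all distributions $\psi$,
\begin{equation}\label{eq:relation}
\av{f\circ\cL}_N(e)=(\Pi_N\av f_N)(e),\qquad\psi_N(e)=(\Phi_N\psi_N)(e)\,.
\end{equation}
If $f$ is locally constant on charts, so is $f\circ\cL$.
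\end{lem}

\begin{proof}
Take a ball $B$ of class $e$ in an integral chart $Y$, reducing to $y_0\in Y(\Fq)$. Let $\Sigma\to Y_{\Fq}$ parametrize subbundles on $C_i$ of the same rank and degree as $L$. The stack of bundles on $C_i$ with a subbundle is smooth, and so is the map from $Y_{\Fq}$ to bundles on $C_i$. Hence $\Sigma$ is smooth over $\Fq$.

By \eqref{eq:vanish}, $\Sigma\to Y_{\Fq}$ is unramified at $(y_0,L)$, with normal space $H^1(\fa/\fb)$. After \'etale localization at $y_0$, we may take $\Sigma$ to be the closed subscheme $\varpi=t_1=\dots=t_k=0$, where the $t_i$ are part of a coordinate system.

Let $\hat Y\to Y$ be given by $t_i=\varpi t_i'$. It is smooth over $\cO$ and has the same generic fibre as $Y$. In $\hat Y(\cO)$ the set $B$ is a disjoint union of balls of level $N$, and the two canonical measures on $B$ are proportional. The special fibre of $\hat Y$ maps into $\Sigma$. So the elementary modification exists in the family over $\hat Y$, and it defines $\hat u\colon\hat Y\to\cB$ inducing $\cL$ on $B$.

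We claim that $\hat u$ is smooth along $B$. At a point of $B$, the tangent lattice of $\hat Y$ is the kernel of
$$T_Y\twoheadrightarrow H^1(\cX,\fa)\to H^1(\fa/\fb)\,.$$
By \eqref{eq:vanish}, $H^1(\cX,\fb)$ is the kernel of the second arrow, and it maps onto $H^1(\cX,\fa')$. By Section~\ref{sec:elem}, the Kodaira--Spencer map of $\hat u$ is therefore onto. This proves the claim.

Let $\Pi_N(e,e')$ be the proportion of the level $N$ balls of $\hat Y$ inside $B$ which have class $e'$ under $\hat u$. Averaging over these balls gives \eqref{eq:relation}. The factor $c(e)$ is the change of trivialization \eqref{eq:weight}. The last assertion holds because $\hat u$ is a chart along $B$.
\end{proof}

Let $S_m\subset\cB(\cO)$ be the set of $\cE$ for which $\cE,\cL\cE,\dots,\cL^{m-1}\cE$ are all deep. It is open and closed in every chart. Put $S_\infty=\bigcap_mS_m$.

\begin{prop}\label{prop:finite}
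Let $D_N$ be the restriction of the matrix $\Phi_N$ to the deep points with $I\leq d$. Then $D_N^m\to0$ as $m\to\infty$. Consequently $\psi_N$ is determined by its values at shallow points, and $\dim\cS_N<\infty$.
\end{prop}

\begin{proof}
The set $\cB(\Fq)$ is countable. By Proposition~\ref{prop:integrable}, a suitable series of elements of $\cS^\circ$ therefore gives a locally integrable half-density $h$ which is positive on $\cB^\circ(F)$. Regard it as a function on $\cB(\cO)$. Then $h=c\cdot(h\circ\cL)$ at deep points. By induction, \eqref{eq:relation} gives
$$D_N^mh_N=\av{1_{S_{m+1}}h}_N\leq h_N$$
on the deep points with $I\leq d$.

On this finite set $h_N$ is bounded below by a positive constant. Since $c\geq q^{1/2}$,
$$\av{1_{S_{m+1}}}_N\leq q^{-m/2}D_N^m1\ll q^{-m/2}h_N\,.$$
So $S_\infty$ is null, and dominated convergence gives $D_N^mh_N\to0$. As $D_N$ has nonnegative entries, $D_N^m\to0$. In particular $1-D_N$ is invertible, and we can solve \eqref{eq:relation} for the values of $\psi_N$ at deep points.
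\end{proof}

\begin{exa}
Suppose $\cX$ is smooth and $n=2$. Let $e=\PP(L\oplus Q)\in\cB(\Fq)$, with $d=\deg L-\deg Q>2g-2$. Then $c(e)=q^d$. If $\cE$ is a random lift of $e$, the reduction of $\cL\cE$ is a uniformly random extension $e_\xi$, with $\xi$ in the space $\operatorname{Ext}^1(L,Q)$ of dimension $d+g-1$. The relation reads
$$(1-q^{1-g})\,\psi_1(e)=q^{1-g}\sum_{\xi\neq0}\psi_1(e_\xi)\,.$$
The bundles on the right are less unstable than $e$, and the coefficient on the left is nonzero because $g\geq2$.
\end{exa}

\subsection{Limit measures}

\begin{defn}
A \emph{Hecke sequence} is a sequence of functions $f_j\colon\cB(\cO_{N_j})\to[0,\infty)$, with $N_j\to\infty$, such that
\begin{enumerate}
\item $\norm{f_j}=1$;
\item $f_j\leq\Phi_{N_j}f_j$ at deep points;
\item $f_j\leq C\,Hf_j$ for a constant $C$ independent of $j$.
\end{enumerate}
\end{defn}

The functions in Theorem~\ref{thm:nonconc} form a Hecke sequence, by \eqref{eq:level} and \eqref{eq:relation}.

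Averaging (2) gives $\av{f_j}_1\leq\Phi_1\av{f_j}_1$ at deep points. By (1) and Proposition~\ref{prop:finite}, $\av{f_j}_1(e)$ is then bounded in $j$ for each $e$. Fix a non-principal ultrafilter on the indices. Along it, $f_j\,dy$ converges to a finite measure $\nu_Y$ on $Y(\cO)$, for every integral chart $Y$. We call $\nu=(\nu_Y)$ a \emph{limit measure}.

For a smooth map $s\colon Y_1\to Y_2$ of integral charts, $\nu_{Y_1}$ is the integral against $\nu_{Y_2}$ of the canonical measures on the fibres of $s$. Condition (3) gives
\begin{equation}\label{eq:subharmonic}
\nu_Y\leq C\,\pi_*\nu_{Y'}\,.
\end{equation}

\begin{lem}\label{lem:base}
A limit measure gives zero mass to $S_\infty$.
\end{lem}

\begin{proof}
Fix $m$ and $d$. For large $j$, the sets $S_1,\dots,S_{m+1}$ are unions of classes of level $N_j$ within $\{I\leq d\}$. Condition (2) says that $f_j\leq c\av{f_j\circ\cL}_{N_j}$ at deep points. Multiplying by $1_{S_{k+1}}$ and averaging gives
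$$\av{1_{S_{k+1}}f_j}_1\leq D_1\av{1_{S_k}f_j}_1\qquad(1\leq k\leq m).$$
Thus $\av{1_{S_{m+1}}f_j}_1\leq D_1^m\av{f_j}_1$. Since $S_{m+1}$ is open and closed we may pass to the limit in $j$. Then let $m\to\infty$.
\end{proof}

\section{Regularity}\label{sec:regular}
In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:cusp}. Non-concentration enters through the following consequence, proved in Section~\ref{sec:nonconc}.

\begin{prop}\label{prop:critical}
There is $l\geq1$ with the following property. Let $Y$ be an integral chart and $Y'=Y\times_\cB\cZ^l$. Let $\Sigma\subset Y'(\cO)$ be the set of points at whose generic fibre $(\pi,u')\colon Y'_F\to Y_F\times\cB_F$ is not smooth. Then $\nu_{Y'}(\Sigma)=0$ for every limit measure $\nu$.
\end{prop}

\subsection{Eigendistributions}
In the manner of Doeblin, we split $H^l$ into an operator of finite rank and a small remainder.

\begin{lem}\label{lem:split}
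Let $\Omega\subset Y'(\cO)$ be a compact open neighbourhood of $\Sigma$. There are $N_0$, finitely many $\phi_i\in\cS$, and locally constant functions $a_i$ on $Y(\cO)$, such that
$$\int_{Y(\cO)}\Bigl|H^l\psi_N-\sum_i\av{\phi_i,\psi}a_i\Bigr|\,dy\leq\int_\Omega\abs{\psi_N}\,dy'$$
for every distribution $\psi$ and every $N\geq N_0$.
\end{lem}

\begin{proof}
On $Y(\cO)$ we have
$$u^*(H^l\psi)=\pi_!(1_\Omega u'^*\psi)+\pi_!(1_{\Omega^c}u'^*\psi)\,.$$
Once $\Omega$ is a union of balls of level $N$, the level $N$ average of the first term has $L^1$-norm at most $\int_\Omega\abs{\psi_N}$.

For the second term, let $s_1,s_2$ be the projections of $Y'\times_\cB Y'$. Lift $1_{\Omega^c}\,dy'$ through the surjective submersion $s_1$ to a test density supported over $\Omega^c$. On its support the map $(\pi s_1,s_2)$ to $Y_F\times Y'_F$ is smooth. The pushforward is therefore a locally constant kernel of compact support, that is, a finite sum of products. So the second term has the form $\sum_i\av{\phi_i,\psi}a_i$. For large $N$ it equals its own level $N$ average.
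\end{proof}

By \eqref{eq:level} and Proposition~\ref{prop:finite}, $\cS$ is the direct sum of the generalized eigenspaces $\cS(H,\lambda)$ of $H^t$. Fix an integral chart $Y_0$ meeting every shallow class, so that $\norm f\leq C_0\int_{Y_0(\cO)}f$ for all $f\geq0$.

\begin{prop}\label{prop:decay}
For each $\epsilon>0$, the space $\bigoplus_{\abs\lambda\geq\epsilon}\cS(H,\lambda)$ is finite-dimensional.
\end{prop}

\begin{proof}
Suppose not. Then for every $j$ there is $N_j>j$ such that $H^t$ has an eigenvalue $\lambda_j$ on $\cS_{N_j}/\cS_j$ with $\abs{\lambda_j}\geq\epsilon$. Take an eigenvector in the dual space and extend it to a distribution $\psi^{(j)}$.

The function $\psi^{(j)}_{N_j}$ is a nonzero eigenfunction of $H$. By Proposition~\ref{prop:finite} we may rescale so that the $f_j=|\psi^{(j)}_{N_j}|$ form a Hecke sequence. Let $\nu$ be a limit measure. Take $Y=Y_0$, and use Proposition~\ref{prop:critical} to choose $\Omega$ with $\nu_{Y'}(\Omega)<\epsilon^l/C_0$.

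For large $j$ the elements $\phi_i$ of Lemma~\ref{lem:split} lie in $\cS_j$, so $\psi^{(j)}$ kills them. The lemma then gives $\epsilon^l/C_0\leq\int_\Omega f_j$. In the limit this contradicts the choice of $\Omega$.
\end{proof}

\begin{prop}\label{prop:regular}
Let $\lambda\neq0$. Every distribution which factors through the projection $\cS\to\cS(H,\lambda)$ is locally integrable.
\end{prop}

\begin{proof}
These distributions form a finite-dimensional space on which $H$ is invertible, and we may assume it is nonzero. Choose a basis $\psi^1,\dots,\psi^k$ and put $f_N=\sum_b|\psi^b_N|$. The numbers $t_N=\norm{f_N}$ are nondecreasing and eventually positive. Each $\psi^b$ is a linear combination of the $H\psi^{b'}$, so the $f_N/t_N$ form a Hecke sequence. Let $\nu$ be a limit measure.

Given an integral chart $Y$ and $\eta>0$, choose $\Omega$ with $\nu_{Y'}(\Omega)<\eta$. Express the $\psi^b$ in terms of the $H^l\psi^{b'}$ and apply Lemma~\ref{lem:split}. We obtain locally constant functions $v^b$ on $Y(\cO)$ such that, for infinitely many $N$,
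\begin{equation}\label{eq:approx}
\sum_b\int_{Y(\cO)}|\psi^b_N-v^b|\,dy\leq C_1\eta\,t_N\,.
\end{equation}
Here $C_1$ depends only on the basis.

Taking $Y=Y_0$ and $\eta<1/(2C_0C_1)$ shows that $t_N$ is bounded. For arbitrary $Y$ and $\eta$, \eqref{eq:approx} now shows that $\psi^b$ is a finite measure on $Y(\cO)$, within $O(\eta)$ of $v^b\,dy$ in total variation. Hence it is absolutely continuous.
\end{proof}

\subsection{Colliding points}
The next argument uses the description of torsion sheaves by matrices, familiar from Laumon's work on Hecke functors. It also uses Harish-Chandra's density theorem \cite[Thm.~3.1]{HC}: if all regular semisimple orbital integrals of $f\in C_c^\infty(\gl_d(F))$ vanish, then every invariant distribution vanishes on $f$.

Let $\mathfrak m$ be the commutative algebra of polynomials without constant term in the operators $H_{1,x}^t$, as $x$ ranges over all closed points.

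\begin{prop}\label{prop:collide}
For every $\phi\in\cS$ there is $A\in\mathfrak m$ with $A\phi=\phi$.
\end{prop}

\begin{proof}
If $A$ and $A'$ work for $\phi$ and $\phi'$, then $A+A'-AA'$ works for $\phi+\phi'$. So we may take $\phi$ to be a test density on a connected chart $Y$ carrying a vector bundle $V$.

Choose a closed point $x$ and a rational function $z$, \'etale at $x$, such that $z(x)$ generates the residue field. Put $d=n\deg x$. Let $Z\to Y$ parametrize exact sequences
$$0\to V'\to V\to T\to0,$$
where $T$ is torsion of degree $d$, and $z$ is regular, \'etale and injective on its geometric support. Let $\tilde Z\to Z$ be the $\GL_d$-torsor of bases of $\Gamma(T)$. The action of $z$ gives a map $a\colon\tilde Z\to\gl_d$.

The map $(\PP(V'),a)\colon\tilde Z\to\cB\times\gl_d$ is smooth. Indeed, deformations of $a$ give deformations of $T$, and extension classes lift because $\operatorname{Ext}^2(T,V')=0$. The resulting deformation of $V$ comes from $Y$ up to a line bundle, which is trivial near the support of $T$. Similarly $\tilde Z\to Y\times\gl_d$ is smooth.

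Write $\lambda(\cdot,\cdot)=\det R\Hom(\cdot,\cdot)$. By additivity,
$$\lambda(V,V)=\lambda(V',V')\,\lambda(V',T)\,\lambda(T,V)\,.$$
Serre duality and $dz$ give $\lambda(T,V)=\lambda(V,T)=\lambda(V',T)\lambda(T,T)$. The line $\lambda(T,T)$ is trivial, since $R\Hom(T,T)$ is the two-term complex given by $[z,\cdot]$ on $\End_F\Gamma(T)$. Also $\Hom(V',T)$ is the tangent space of $Z/Y$. Therefore
$$\omega_{\PP(V')}\simeq\omega_{\PP(V)}\otimes\omega_{Z/Y}^2\,.$$

Let $\Delta$ be a small compact open neighbourhood of the divisor $nx$ in $(\operatorname{Sym}^dX)(F)$, on which $D\mapsto z_*D$ is injective. By the last isomorphism and properness of the Quot scheme, $\phi$ pulls back to a test density on the part of $Z(F)$ where $\operatorname{div}T\in\Delta$. Lift it to a test density on $\tilde Z(F)$, and integrate over the fibres of $a$, which are charts. We obtain
$$f\in C_c^\infty(\gl_d(F))\otimes\cS\,.$$
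An orbital integral of $f$ is an integral of $\phi$ over the locus in $Z$ where $T$ has a fixed isomorphism type. We need two cases.

For a regular semisimple orbit, the integral either vanishes or is taken over the modifications of type $1$ at the points of a reduced divisor $D\in\Delta$. For the semisimple orbit with characteristic polynomial $z_*(nx)$, it is taken over the locus $V'=V(-x)$, a copy of $Y$.

In each case the density along the fibres over $Y$ comes from an algebraic isomorphism of line bundles, functorial in $V$. It differs by a unit from the isomorphism defining $\prod_{y\in D}H_{1,y}$, respectively the identity operator. The fibres are proper and connected, so this unit comes from $\Bun_n$. By Lemma~\ref{lem:moves} it is constant on $Y$.

Hence all regular semisimple orbital integrals of $f$ lie in $\mathfrak m\phi$, and one singular orbital integral is a nonzero multiple of $\phi$. By the density theorem, every linear functional which kills $\mathfrak m\phi$ kills $\phi$. Thus $\phi\in\mathfrak m\phi$.
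\end{proof}

\subsection{The spectral decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $\cS$ does not depend on a model. So Propositions~\ref{prop:decay} and~\ref{prop:regular} apply to every $H_{r,x}$, each with its own model.

Let $\phi\in\cS$, and let $A\phi=\phi$ as in Proposition~\ref{prop:collide}. Decompose $\phi$ under the finitely many operators occurring in $A$. The component on which they are all nilpotent is fixed by $A$, so it vanishes. Hence $\cS$ is the sum of the spaces $\cS(H_{1,x},\lambda)$ with $\lambda\neq0$, which are finite-dimensional and $\mathfrak m$-stable.

It follows that $\cS$ is the direct sum of the joint generalized eigenspaces $\cS_\chi$ of $\mathfrak m$. Each lies in some $\cS(H_{1,x},\lambda)$ with $\lambda\neq0$. By Proposition~\ref{prop:regular}, every distribution factoring through the projection to some $\cS_\chi$ is locally integrable. These distributions separate the elements of $\cS$, so $\iota$ is injective by \eqref{eq:iota}.

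Let $\cS'$ be the span of the elements $Th$, where $h\in\cS^\circ$ and $T$ is a word in the $H_{r,x}$, possibly empty. Being $\mathfrak m$-stable, $\cS'$ is the sum of its intersections with the $\cS_\chi$. If $\cS'\neq\cS$, some nonzero locally integrable distribution would vanish on $\cS^\circ$. This is impossible, so $\cS'=\cS$.

By \eqref{eq:adjoint} and \eqref{eq:iota}, $\iota(Th)$ is the result of applying the integral operator $T$ to the locally integrable half-density $h$. Let $T^*$ be the adjoint word. Proposition~\ref{prop:integrable} gives
$$\int\abs{Th}^2\leq\int\abs h\cdot T^*T\abs h<\infty\,.$$
So $\iota(\cS)\subset L^2$, and the image is dense because it contains $\cS^\circ$.

We also see that all the $H_{r,x}$ commute on $\cS$, and that $H_{n-r,x}$ is adjoint to $H_{r,x}$. They preserve each $\cS_\chi$ and are simultaneously diagonalizable there. This proves (1).

The joint eigenspaces are mutually orthogonal. The eigenvalues of each $H_{r,x}$ are bounded by Proposition~\ref{prop:decay}, so it extends to a bounded normal operator on $L^2$. A joint eigenfunction in $L^2$ is orthogonal to all but one of the eigenspaces in $\iota(\cS)$, and so belongs to that one. This proves (2).

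Finally, the Hecke algebra acts locally finitely and preserves the $\Q(\sqrt q)$-structure. Every eigenvector therefore lies in the complexification of a finite-dimensional Hecke-stable $\Q(\sqrt q)$-space. Its eigenvalues form a character of a finite-dimensional commutative $\Q(\sqrt q)$-algebra acting faithfully on that space. This proves (3).
\end{proof}

\subsection{Cusp forms over the residue field}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Take $\cX$ smooth. Present an open substack containing the support of $f$ as $[Y/\GL_M]$ over $\cO$. The extensions of $E\in\cB^\circ(F)$ in this substack are the $\GL_M(\cO)$-orbits in $Y(\cO)$ over $E$. So \eqref{eq:Theta} is the image under $\iota$ of the test density $f\,dy/\vol(\GL_M(\cO))$ on $Y(\cO)$. Counting points of $Y(\Fq)$ gives
$$\int\Theta(f)\psi=q^{-\dim\cB}\sum_e\frac{f(e)\psi_1(e)}{\#\Aut(e)}$$
for locally integrable $\psi$. We showed above that $\iota(\cS)$ consists of locally integrable half-densities. It therefore suffices to prove that $\Theta(f)_1=f$.

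The number $\Theta(f)_1(e)$ is the average, over the lifts $\cE$ of $e$, of
\begin{equation}\label{eq:models}
\sum_{\cE'}f(\cE'|_C)\abs{\sigma_{\cE'}/\sigma_\cE}^{1/2}.
\end{equation}
Here $\cE'$ runs over the extensions of $\cE_F$. The sum and the average converge absolutely, as one sees by replacing $f$ with $\abs f$.

Extensions correspond to homothety classes of lattices at the generic point of $C$. Each has a position $\lambda_1\geq\dots\geq\lambda_n=0$ relative to $\cE$. The term $\lambda=0$ is $f(e)$. We show that each $\lambda\neq0$ contributes zero.

Fix $N$ large in terms of $\lambda$, so that the terms of position $\lambda$ depend only on $\cE$ modulo $\varpi^N$. Let $K$ be the local ring of $\cX\otimes\cO_N$ at its generic point, and let $\A$ be the ring of adeles of this curve. Let $G_1(K)$ and $G_1(\A)$ be the kernels of reduction modulo $\varpi$ in $\PGL_n(K)$ and $\PGL_n(\A)$.

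Fix one generically trivialized lift of $e$ to $\cO_N$. The other lifts are obtained by moving its local lattices by elements $\gamma\in G_1(\A)$. Our average is the integral for the invariant probability measure on $G_1(K)\backslash G_1(\A)$. Indeed, both measures choose the successive lifts uniformly in torsors under $H^1(C,\ad e)$.

The terms of position $\lambda$ are indexed by the submodules $\Lambda\subset K^n$ which have the form $\bigoplus\varpi^{\lambda_a}K$ in some basis. The local lattices of $\cE'$ are the intersections of those of $\cE$ with the completions of $\Lambda$. Unfolding the sum over one $G_1(K)$-orbit gives an integral over $J(K)\backslash G_1(\A)$, where $J$ is the stabilizer of $\Lambda$ in $G_1$. These groups are nilpotent, hence unimodular. We may therefore first replace $\gamma$ by $s\gamma$ and integrate over $s\in J(K)\backslash J(\A)$.

The weight in \eqref{eq:models} is $q^{(\chi(\fa'/\fb)-\chi(\fa/\fb))/2}$, where $\fa,\fa'$ are the adjoint bundles and $\fb=\fa\cap\fa'$. The sheaves $\fa/\fb$ and $\fa'/\fb$ embed in their generic stalks. Their Euler characteristics are thus determined by the volumes of their adelic lattices. The group $J(\A)$ has finite exponent, so it preserves these volumes. Hence the weight is independent of $s$.

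In a basis adapted to $\Lambda$, the element $s$ acts on $\Lambda/\varpi\Lambda$ by a matrix whose $(a,b)$ entry is arbitrary if $\lambda_a>\lambda_b$, and is $\delta_{ab}$ otherwise. So $J$ maps onto the unipotent radical of a proper parabolic subgroup, on both rational and adelic points. The bundle $\cE'|_C$ is moved by the image of $s$. The integral over $s$ is therefore a constant term of $f$, which vanishes by cuspidality.
\end{proof}

\section{Substacks parallel to the Hecke correspondence}\label{sec:parallel}
In this section we work over $\bar F$. By a \emph{move} we mean a passage from $V$ to $V''$, where $V$ and $V''$ have a common modification $V'$ of type $r$ at $x$.

\begin{lem}\label{lem:moves}
Any two geometric points of a component of $\cB$ are joined by finitely many moves. Regular functions on $\Bun_n$ are locally constant.
\end{lem}

\begin{proof}
We change the lattice at a single geometric point $x_1$ over $x$, with uniformizer $t$. Two bundles with isomorphic determinants are isomorphic on the affine curve $X\setminus\{x_1\}$. They therefore correspond to two lattices of equal volume at $x_1$.

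By the theory of elementary divisors, it is enough to join lattices $\Lambda,\Lambda''$ whose intersection has colength one in each. We have $t(\Lambda+\Lambda'')\subset\Lambda\cap\Lambda''$, and these two lattices have colengths $n-1$ and $1$ in $\Lambda$. Any intermediate lattice of colength $r$ gives the required move.

Since $\operatorname{Pic}^0(X)$ is divisible, two bundles of equal degree have isomorphic determinants after a twist. This proves the first assertion. Moves and twists by $\operatorname{Pic}^0(X)$ take place in complete connected families, which proves the second.
\end{proof}

\begin{defn}
Let $\cN\subset\cZ^l$ be closed. The fibre $p_1^{-1}(E')$ is \emph{parallel} to $\cN$ if it is contained in $\cN$, and \emph{transverse} otherwise. Write $\Par(\cN)$ for the set of $E'$ with parallel fibre. For closed $W\subset\cB$, put $\Par(W)=\Par(p_0^{-1}W)$, with $l=1$.
\end{defn}

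Since $p_1$ is open, $\Par(\cN)$ is closed. It is defined over $F$ if $\cN$ is. The fibres are irreducible, so a transverse fibre meets $\cN$ in a nowhere dense subset.

\begin{prop}\label{prop:codim}
If $W$ is nonempty, closed and nowhere dense, then $\codim\Par(W)>\codim W$.
\end{prop}

\begin{proof}
Preimages under $p_0$ and $p_1$ preserve irreducibility and codimension. Let $P$ be an irreducible component of $\Par(W)$. Then $p_1^{-1}P\subset p_0^{-1}W'$ for some irreducible component $W'$ of $W$.

If $\codim P\leq\codim W$, this inclusion is an equality. Then every modification of a point of $W'$ lies in $P$, and every bundle with a modification in $P$ lies in $W'$. So $W'$ is stable under moves. By Lemma~\ref{lem:moves} it is a component of $\cB$, a contradiction.
\end{proof}

\begin{cor}\label{cor:smooth}
For large $l$, the map $(p_0,p_1)\colon\cZ^l\to\cB\times\cB$ is smooth on a dense open substack.
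\end{cor}

\begin{proof}
Fix a geometric point $E'$. Let $W_l$ be the closure of $p_0(p_1^{-1}E')$ for the $l$-fold correspondence. It is irreducible, and $W_l\subset\Par(W_{l+1})$. By Proposition~\ref{prop:codim}, its codimension decreases strictly until it reaches zero, and then stays zero.

For large $l$ the map $p_1^{-1}(E')\to\cB$ thus dominates a component. In characteristic zero it is then smooth at some point. As $p_1$ is smooth, $(p_0,p_1)$ is smooth at that point. Apply this to one $E'$ in each component of $\cB$.
\end{proof}

\section{Non-concentration on closed substacks}\label{sec:nonconc}
Fix a limit measure $\nu$. For a closed substack $W\subset\cB_F$, write $\nu(W)=0$ if in every integral chart the points with generic fibre in $W$ form a $\nu$-null set. The inductive step says that only parallel fibres can contribute mass.

\begin{prop}\label{prop:step}
Let $\cN\subset\cZ^l_F$ be closed, and suppose that $\nu(\Par(\cN))=0$. Let $Y$ be an integral chart and $Y'=Y\times_\cB\cZ^l$. Then the points of $Y'(\cO)$ with generic fibre in $\cN$ form a $\nu_{Y'}$-null set.
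\end{prop}

\begin{proof}
Those points which $u'$ sends into $\Par(\cN)$ form a null set by hypothesis. Let $A$ be the set of the remaining ones.

The projections $s_1,s_2$ of $Y''=Y'\times_\cB Y'$ are smooth maps of integral charts. They are surjective on $\cO$-points, because of the diagonal. Disintegrating along $s_1$, it suffices to show that $\nu_{Y''}(s_1^{-1}A)=0$. Disintegrating along $s_2$, it suffices to show that $s_1^{-1}A$ meets every fibre of $s_2$ in a set of canonical measure zero.

Consider the fibre over a point whose image in $\cB(F)$ is $E'$. If $E'\in\Par(\cN)$, it does not meet $s_1^{-1}A$. Otherwise its generic fibre is $Y_F\times_\cB p_1^{-1}(E')$, which is smooth over the transverse fibre $p_1^{-1}(E')$. The preimage of $\cN$ is then a nowhere dense closed subvariety of it, and so has measure zero.
\end{proof}

\begin{thm}\label{thm:induction}
For every nowhere dense closed substack $W\subset\cB_F$ we have $\nu(W)=0$.
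\end{thm}

\begin{proof}
We use descending induction on $\codim W$. Let $h_0$ be the maximum of $\dim H^0(\ad e)$ over the finitely many shallow $e\in\cB(\Fq)$.

Suppose first that $\codim W>\dim\cB+h_0$. Every $E\in W(F)$ then has $\dim\Aut(E)>h_0$. By semicontinuity, $E$ has no shallow extension. Since $\cL$ preserves generic fibres, all extensions of $E$ lie in $S_\infty$. Lemma~\ref{lem:base} gives $\nu(W)=0$.

For general nonempty $W$, Proposition~\ref{prop:codim} and the inductive hypothesis give $\nu(\Par(W))=0$. Apply Proposition~\ref{prop:step} to $\cN=p_0^{-1}W$. It shows that the preimage under $\pi$ of $\{y\mid y_F\in W\}$ is $\nu_{Y'}$-null. By \eqref{eq:subharmonic}, $\nu(W)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconc} and Proposition~\ref{prop:critical}]
Any weak-* limit on a given chart is the limit along some ultrafilter. So Theorem~\ref{thm:nonconc} is a case of Theorem~\ref{thm:induction}.

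For the proposition, take $l$ as in Corollary~\ref{cor:smooth}, and let $\cN\subset\cZ^l_F$ be the locus where $(p_0,p_1)$ is not smooth. It is nowhere dense, hence so is $\Par(\cN)$. By Theorem~\ref{thm:induction} we have $\nu(\Par(\cN))=0$. The set $\Sigma$ lies over $\cN$, so Proposition~\ref{prop:step} gives $\nu_{Y'}(\Sigma)=0$.
\end{proof}

\end{document}
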